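# Dissipation time and cut-off phenomenon for noisy hyperbolic dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the dissipation time of volume preserving hyperbolic dynamics perturbed by a noise of size $\epsilon$. For area preserving Anosov maps of the two-torus, and for advection–diffusion along three-dimensional contact Anosov flows, it is asymptotic to $\max\{2/\lambda,\,1/\lambda_*\}\log(1/\epsilon)$. Here $\lambda$ is the Lyapunov exponent of the volume and $\lambda_*$ is the smallest Lyapunov exponent of an invariant measure. Both terms of the maximum occur. We also prove the conjecture of Iyer, Lu and Nolen on the mixing time of noisy Bernoulli maps, with a bounded window, and answer their questions on cut-off and on the baker's map.

## 1. Introduction

### 1.1. Noisy hyperbolic dynamics

The concentration of a dye that is stirred by an incompressible velocity field $V_0$ and diffuses slowly solves
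$$\partial_t\rho+V_0\cdot\nabla\rho=\epsilon^2\Delta\rho. \tag{1.1}$$
The standard discrete-time model is the Markov chain
$$X_{n+1}=f(X_n)+\epsilon\zeta_{n+1} \tag{1.2}$$
on a torus, where $f$ preserves volume and the $\zeta_n$ are i.i.d. In both cases the normalized volume $\mu$ is stationary. Chaotic stirring reduces the relaxation time from order $\epsilon^{-2}$ to order
$$L:=\log(1/\epsilon).$$
This article identifies the constant in front of $L$.

### 1.2. Cut-off phenomenon

Let $T^t$ be the Markov semigroup and let $\Pi b=\int b\,d\mu$.

**Definition 1.1.** Set
$$d_2(t)=\|T^t-\Pi\|_{L^2\to L^2},\qquad d_{\rm TV}(t)=\sup_x\sup_A|\mathbb P_x(X_t\in A)-\mu(A)|.$$
Both functions are non-increasing. For $\delta\in(0,1)$, the *dissipation time* $t_{\rm dis}(\delta)$ and the *mixing time* $t_{\rm mix}(\delta)$ are the first times at which $d_2\le\delta$ and $d_{\rm TV}\le\delta$, respectively. There is *cut-off* for either distance if the leading order of the corresponding time, as $\epsilon\to0$, does not depend on $\delta$.

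Both distances are suprema over initial data, which may concentrate near exceptional orbits as $\epsilon\to0$. For this reason the Lyapunov exponent of $\mu$ does not determine them.

### 1.3. Known results on the dissipation time

Fannjiang and Wołowski [10] computed $t_{\rm dis}$ to leading order for linear automorphisms of the torus, using Fourier series and arithmetic. For nonlinear Anosov maps, Fannjiang, Nonnenmacher and Wołowski [9] obtained upper and lower bounds of order $L$ with different constants. Tao and Zworski [20] proved a bound of order $L$ for (1.1) along contact Anosov flows. The same order is known for several random or piecewise linear flows [3, 5, 7, 19], and bounds of order $L^2$ were derived from exponential mixing in [6, 11]. Numerical evidence for cut-off in chaotic mixing appears in [18]. To our knowledge, the existence and the value of $\lim t_{\rm dis}/L$ have remained open for nonlinear Anosov systems.

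Iyer, Lu and Nolen [13] studied (1.2) for piecewise linear Bernoulli maps of $\mathbb T^d$ whose branches have volumes $p_i$. They proved that $t_{\rm mix}=O(L)$ and conjectured
$$t_{\rm mix}(\delta)\le \frac{dL}{\log(1/p_{\max})}+C(\delta)\log (1+L). \tag{1.3}$$
Their bounds on $t_{\rm dis}$ match only when all the $p_i$ are equal. They asked whether cut-off holds for unequal $p_i$, and whether $t_{\rm mix}=O(L)$ for the baker's map.

### 1.4. Cut-off near a stable equilibrium

Our method comes from the work of Lee, Ramil and Seo [16] on the underdamped Langevin dynamics, which builds on Barrera and Jara [2]. Their argument has two parts. They compare the noisy path with the zero-noise path in a metric adapted to the linearized flow, and absorb the nonlinear error by a quadratic Gronwall inequality. They then use the smoothing produced by the noise during a short time to pass to total variation. Cut-off occurs when the linearized flow has bridged the macroscopic scale and the scale of the noise. Three difficulties arise when these two steps are applied to a hyperbolic system.

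The first is that the linearized flow expands, so the comparison lasts only for a time $\tau^+(X_0)$ that depends on the initial point. In Section 4 we therefore also run it backward from $X_n$, for a time $\tau^-(X_n)$.

The second is that smoothing is only partial. The forward evolution regularizes along the unstable direction, and the backward evolution along the stable direction (Section 5). In dimension three neither acts on the direction of the flow. Section 6 resolves this by a compactness argument, which uses the contact structure.

The third is that an operator norm sees the rare orbits for which the two time intervals overlap. In Section 7 we show that, beyond the critical time, each such orbit is improbable when seen from one of its two ends.

We also use several classical devices. Lemma 5.1 is a Lasota–Yorke inequality in the spirit of [4]. Section 6 combines Hopf's argument, Margulis's thickening argument and the idea of the div–curl lemma. Section 3 uses Nummelin's splitting.

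## 2. Model and Main Results

### 2.1. Anosov models

**Assumption 2.1.** We are in one of the following two settings.

**(I)** $M=\mathbb T^2$, $f$ is a smooth area preserving Anosov diffeomorphism, and $X$ is the chain (1.2) with standard Gaussian $\zeta_n$.

**(II)** $M$ is a closed connected three-manifold with a contact form $\alpha$, and $\mu$ is proportional to $\alpha\wedge d\alpha$. The Reeb field $V_0$ generates an Anosov flow with orientable stable and unstable bundles, and $f$ is its time-one map. The process solves
$$dX_t=V_0(X_t)\,dt+\sqrt2\,\epsilon\sum_{i\ge1}V_i(X_t)\circ dB^i_t,$$
where $V_1,V_2,\dots$ are finitely many smooth divergence-free fields that span every tangent space. Its density solves (1.1) with $\Delta=\sum_{i\ge1}V_i^2$.

Let $E^u$ and $E^s$ be the unstable and stable line bundles. Define
$$\lambda=\int\log|Df|_{E^u}|\,d\mu,\qquad \lambda_*=\min_\nu\int\log|Df|_{E^u}|\,d\nu,$$
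where $\nu$ ranges over the $f$-invariant probability measures. Then $0<\lambda_*\le\lambda$.

**Theorem 2.2.** *Under Assumption 2.1, for every $\delta\in(0,1)$,*
$$\lim_{\epsilon\to0}\frac{t_{\rm dis}(\delta)}{\log(1/\epsilon)}=c_*:=\max\Big\{\frac2\lambda,\ \frac1{\lambda_*}\Big\}.$$

The proof is given in Section 7.

**Remark 2.3.**

1. *Geodesic flows.* Setting (II) contains the geodesic flow of every closed oriented surface of negative curvature, with the Sasaki Laplacian. In curvature $-1$ we get $t_{\rm dis}\sim\log(1/\epsilon^2)$.

2. *Linear maps.* If $f$ is linear, then $\lambda_*=\lambda$ and we recover the value $2/\lambda$ of [10].

3. *The second regime.* For $0\le\theta<1$, consider Lewowicz's maps [17]
$$f(x,y)=\big(2x+y-\tfrac{\theta}{2\pi}\sin2\pi x,\ \ x+y-\tfrac{\theta}{2\pi}\sin2\pi x\big).$$
Write $c=\cos2\pi x$. The matrix $Df$ has positive entries and determinant one. On the positive quadrant it multiplies the form $v_1v_2$ by at least $(\sqrt{2-\theta c}+\sqrt{1-\theta c})^2$, which is Wojtkowski's cone estimate [21]. Hence $f$ is Anosov and $\lambda\ge\frac12\log(1+\sqrt2)$. The fixed point $0$ gives $\lambda_*\le\operatorname{arccosh}\frac{3-\theta}2$, which tends to $0$ as $\theta\to1$. Thus $c_*=1/\lambda_*>2/\lambda$ for $\theta$ close to $1$.

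The mixing time has a different constant, which is strictly larger unless $\lambda_*=\lambda$.

**Theorem 2.4.** *In setting (I), for every $\delta\in(0,1)$,*
$$\lim_{\epsilon\to0}\frac{t_{\rm mix}(\delta)}{\log(1/\epsilon)}=\frac1\lambda+\frac1{\lambda_*}.$$

The proof is given in Section 8.

### 2.2. Piecewise linear models

**Assumption 2.5.** The cube $[0,1)^d$ is partitioned into finitely many axis-parallel cubes $E_i$ of volumes $p_i<1$. On $E_i$, the map $\varphi:\mathbb T^d\to\mathbb T^d$ coincides with a similarity $\varphi_i$ of $\overline{E_i}$ onto $[0,1]^d$. The noise has a density $K$ with finite first moment, and $K$ gives positive mass to each open orthant.

The exponents of $\varphi$ are
$$\lambda=\frac1d\sum_i p_i\log\frac1{p_i},\qquad\lambda_*=\frac1d\log\frac1{p_{\max}}.$$

**Theorem 2.6.** *Let Assumption 2.5 hold, consider (1.2) with $f=\varphi$, and fix $\delta\in(0,1)$.*

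1. *If $K$ is bounded away from zero on bounded sets, then $|t_{\rm mix}(\delta)-L/\lambda_*|\le C(\delta)$.*
2. *We have $t_{\rm dis}(\delta)/L\to1/\lambda$.*

The hypothesis of part (1) holds for both classes of noise in [13, Theorem 1.1]. So (1.3) is true, even without the logarithmic term.

For $d=1$, the *baker's map* associated with $\varphi$ is $f(x,y)=(\varphi_i(x),\varphi_i^{-1}(y))$ for $x\in E_i$. Branches may reverse orientation, so folded baker's maps are included.

**Theorem 2.7.** *For a baker's map with standard Gaussian noise and every $\delta\in(0,1)$, we have $t_{\rm mix}(\delta)/L\to1/\lambda+1/\lambda_*$.*

**Notation 2.8.** We write $\langle a,b\rangle=\int ab\,d\mu$ and $T=T^1$. The adjoint $P$ of $T$ evolves densities. Constants $C,c>0$ do not depend on $\epsilon$ and may change from line to line. We always take $\epsilon$ small. "With high probability" means with probability tending to one as $\epsilon\to0$.

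## 3. Piecewise Linear Models

Assumption 2.5 is in force throughout this section. A *cylinder* of depth $t$ is the set of points $z$ for which $z,\dots,\varphi^{t-1}z$ lie in prescribed cubes $E_i$. It is itself a cube. Since $\mathbb E|\zeta|<\infty$, for each $\kappa>0$ we have $\max_{j\le CL}|\zeta_j|\le\epsilon^{-\kappa}$ with high probability.

### 3.1. Elementary lemmata

Let $\operatorname{Var}(a)$ be the total variation of a function $a$ in the open cube $(0,1)^d$.

**Lemma 3.1.** *For all $n\ge0$, $\ \|P^na-\int a\|_1\le C(\epsilon+e^{-\lambda_*n})\operatorname{Var}(a)$.*

*Proof.* We have $P=K_\epsilon U$, where $K_\epsilon$ is convolution with the law of $\epsilon\zeta$ and $Ua=\sum_ip_i\,a\circ\varphi_i^{-1}$. A change of variables gives
$$\operatorname{Var}(Ua)\le e^{-\lambda_*}\operatorname{Var}(a). \tag{3.1}$$
By the Poincaré and trace inequalities, both $\|a-\int a\|_1$ and the variation of $a$ on the torus are at most $C\operatorname{Var}(a)$. Therefore $\|K_\epsilon a-a\|_1\le C\epsilon\operatorname{Var}(a)$. The identity
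$$P^n-U^n=\sum_{j=1}^nP^{n-j}(K_\epsilon-1)U^j$$
and (3.1) give $\|P^na-U^na\|_1\le C\epsilon\operatorname{Var}(a)$. Finally, $\|U^na-\int a\|_1\le Ce^{-\lambda_*n}\operatorname{Var}(a)$. ∎

Let $p_n(x,y)$ be the transition density. As a function of $x$, it is the density at time $n$ of the reversed chain
$$Y_0=y,\qquad Y_j=\varphi_{I_j}^{-1}\big([Y_{j-1}-\epsilon\zeta_j]\big).$$
Here $[\,\cdot\,]$ is reduction modulo $\mathbb Z^d$, and the $I_j$ are i.i.d. with law $(p_i)$, independent of the noise.

**Lemma 3.2.** *Let $\eta>0$ and $n=\lceil(1+\eta)L/\lambda\rceil$. The law of $Y_n$ converges to $\mu$ in total variation, uniformly in $y$.*

*Proof.* We first show that $Y$ avoids the boundary of the unit cube. Fix a cylinder, of some depth $k$, at distance at least $2c_0>0$ from that boundary. From any state, the following has probability at least $c$: the next $k$ indices $I_j$ are those that lead into this cylinder, and each of the next $k$ displacements $-\epsilon\zeta_j$ has size $O(\epsilon)$ and points inward in every coordinate. On this event no reduction takes place, and $Y$ ends at distance at least $c_0$ from the boundary.

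Let $m=\lfloor\kappa L\rfloor$, where $\kappa$ is so small that $p_{\min}^{m/d}\ge\epsilon^{1/4}$ and $\kappa\lambda<\eta/2$. With high probability, every $m$ consecutive times in $[0,n]$ include one at which $Y$ is at distance at least $c_0$ from the boundary, and all $|\zeta_j|\le\epsilon^{-1/4}$. On this event, a distance $D>\epsilon^{3/4}$ to the boundary becomes at least $p_{\min}^{1/d}(D-\epsilon^{3/4})$ in one step. So after time $m$ the distance stays above $c_0\epsilon^{1/4}-m\epsilon^{3/4}$, and no reduction takes place.

Now drive a stationary copy $Y'$ with the same indices and noise up to time $n-1$. By the law of large numbers, with high probability,
$$|Y_{n-1}-Y'_{n-1}|\le\sqrt d\prod_{m<j<n}p_{I_j}^{1/d}\le\epsilon^{1+\eta/4}.$$
Translations are continuous on $L^1$. Hence the last step can be coupled so that $Y_n=Y_n'$ with high probability. ∎

**Lemma 3.3.** *Let $\eta\in(0,1)$, $n=\lfloor(1-\eta)L/\lambda\rfloor$ and $\kappa=\eta/8$. There are sets $G$ with $\mu(G)\to1$ and the following property. If $z\in G$, and if $\operatorname{dist}(z_0,z)$ and all $\operatorname{dist}(z_{j+1},\varphi z_j)$ are at most $\epsilon^{1-\kappa}$, then for $j\le n$ the points $z_j$ and $\varphi^jz$ lie in the same $E_i$ and are within $\epsilon^\kappa$ of each other.*

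*Proof.* Let $G$ be the set of $z$ such that $|D\varphi^n(z)|\le\epsilon^{-1+\eta/2}$ and $\operatorname{dist}(\varphi^jz,\bigcup_i\partial E_i)>\epsilon^\kappa$ for all $j\le n$. The law of large numbers and a union bound give $\mu(G)\to1$. By induction on $j$, the two sequences use the same branches and differ by at most $(n+1)\epsilon^{1-\kappa}\epsilon^{-1+\eta/2}<\epsilon^\kappa$. ∎

### 3.2. Proofs of Theorems 2.6 and 2.7

*Proof of Theorem 2.6.*

**[Step 1]** Upper bound on $t_{\rm mix}$.

For each $R>0$, the density $K$ dominates $c_R$ times the uniform density on $[0,R]^d$, with $c_R>0$. We may thus realize each $\zeta_j$ as uniform on this cube with probability $c_R$, independently in $j$. Let $J$ be the first time this happens. Given $J$ and the past, $X_J$ has a density $a$ with $\operatorname{Var}(a)\le2d/(R\epsilon)$. By Lemma 3.1,
$$d_{\rm TV}(\lceil L/\lambda_*\rceil+k)\le(1-c_R)^k+C/R .$$
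Choose $R$, and then $k$, large in terms of $\delta$.

**[Step 2]** Lower bound on $t_{\rm mix}$.

This bound is also proved in [13]. Let $i_*$ be an index with $p_{i_*}=p_{\max}$. Start at the center $x$ of the cylinder $(i_*,\dots,i_*)$ of depth $t$, whose side is $e^{-\lambda_*t}$. Put $\Xi=\sum_{j\ge1}e^{-\lambda_*j}|\zeta_j|$ and suppose that $\epsilon e^{\lambda_*t}\Xi\le r<1/2$. By induction, $X_j\in E_{i_*}$ for $j<t$ and
$$|X_j-\varphi^jx|\le\epsilon e^{\lambda_*j}\Xi\qquad(j\le t).$$
Hence $d_{\rm TV}(t)\ge1-(2r)^d-C\epsilon e^{\lambda_*t}/r$. Together with Step 1, this proves (1).

**[Step 3]** Dissipation time.

For $n$ as in Lemma 3.2, we have $\|T^n-\Pi\|_{L^1\to L^1}\to0$, while $\|T^n-\Pi\|_{L^\infty\to L^\infty}\le2$. Interpolation gives $d_2(n)\to0$.

For $n$ as in Lemma 3.3, take a smooth $\psi$ with mean zero and $\|\psi\|_2=1$, and let $X_0\sim\mu$. Then
$$d_2(n)\ge\langle\psi\circ\varphi^n,T^n\psi\rangle=\mathbb E[\psi(\varphi^nX_0)\psi(X_n)]\to1.$$
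This proves (2). ∎

**Remark 3.4.** If the $E_i$ are boxes and the branches are affine, then (3.1) holds with the longest side $\vartheta$ of a box in place of $e^{-\lambda_*}$. For $\vartheta<1$, Step 1 gives $t_{\rm mix}(\delta)\le L/\log(1/\vartheta)+C(\delta)$. This settles the order of magnitude in a further question of [13]. We do not determine the sharp constant in that case.

*Proof of Theorem 2.7.* Write $X_j=(x_j,y_j)$, and put $\operatorname{Var}_1(a)=\int\operatorname{Var}(a(\cdot,y))\,dy$.

The transfer operator of the baker's map contracts $\operatorname{Var}_1$ by the factor $p_{\max}=e^{-\lambda_*}$. The vertical noise does not increase $\operatorname{Var}_1$. The horizontal noise changes $a$ by at most $C\epsilon\operatorname{Var}_1(a)$ in $L^1$. The proof of Lemma 3.1 and Step 1 above therefore show that, at time $L/\lambda_*+C(\delta)$, the density of $X$ is within $\delta$ in $L^1$ of a probability density that depends on $y$ alone.

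On such densities, $P$ acts as the chain $y\mapsto[\varphi_I^{-1}(y)+\epsilon\zeta]$. This is the chain $Y$, observed after the noise instead of after the contraction. Lemma 3.2 gives the upper bound.

For the lower bound, take $\eta$ small and put
$$t=\lfloor(1-\eta)L/\lambda_*\rfloor,\quad s=\lfloor(1-2\eta)L/\lambda\rfloor,\quad s'=\lfloor(1-\eta)L/\lambda\rfloor,\quad n=t+s.$$
Choose $x_0$ as in Step 2. With high probability, $x_j\in E_{i_*}$ for all $j<t$.

Let $z_j$ be the point $y_{n-j}$ just before the noise of that step is added. Then $z_j$ lies in the same $E_i$ as $x_{n-j-1}$, and $\varphi z_j=y_{n-j-1}$. So with high probability Lemma 3.3 applies to $(z_j)$ whenever $y_n\in G$. It follows that, with high probability, either $y_n\notin G$ or $\varphi^jy_n\in E_{i_*}$ for all $s\le j<s'$. These conditions define a set of measure at most $\mu(G^c)+p_{\max}^{s'-s}\to0$. Hence $d_{\rm TV}(n)\to1$. ∎

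## 4. Adapted Metric

From now on Assumption 2.1 holds. We use two classical facts.

- The map $f$ is mixing for $\mu$ (see [1, 14]).
- The bundles $E^u$ and $E^s$ are $C^1$. This is [12] in setting (I). In setting (II), [12] gives that the weak bundles are $C^1$, and we intersect them with $\ker\alpha=E^u\oplus E^s$.

In setting (I) the bundles are orientable, because $f$ is topologically conjugate to a linear automorphism [14].

### 4.1. Construction of the metric

Take a nonvanishing $C^1$ section $\tilde e$ of $E^u$, and write $Df\,\tilde e=\pm e^{\tilde u}\,\tilde e\circ f$. For large $N$, the function $u=\frac1N\sum_{j<N}\tilde u\circ f^j$ is positive. It equals $\tilde u+\psi\circ f-\psi$ for a $C^1$ function $\psi$. Put $e_u=e^{-\psi}\tilde e$. Choose the section $e_s$ of $E^s$ so that the frame $(e_u,e_s)$, or $(e_u,e_s,V_0)$ in setting (II), has unit volume. Since $f$ preserves volume,
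$$Df\,e_u=\pm e^{u}\,e_u\circ f,\qquad Df\,e_s=\pm e^{-u}\,e_s\circ f,\qquad u\ge u_0>0. \tag{4.1}$$
We measure distances in the metric that makes this frame orthonormal. In that metric $\|Df\|=e^u$ and $\|Df^{-1}\|=e^{u\circ f^{-1}}$. We write $D_u$ and $D_s$ for differentiation along $e_u$ and $e_s$. Define
$$S_j^+=\sum_{i=0}^{j-1}u\circ f^i,\qquad S_j^-=\sum_{i=1}^{j}u\circ f^{-i},\qquad \tau^\pm=\min\{j:S_j^\pm\ge L\}.$$
Weak limits of empirical measures of orbits are invariant. Consequently
$$\lambda_*j-o(j)\le\min_MS_j^\pm\le\lambda_*j\qquad(j\to\infty). \tag{4.2}$$
From this and the ergodic theorem,
$$\max_M\tau^\pm\le L/\lambda_*+o(L),\qquad \tau^\pm/L\to1/\lambda\ \text{ in $\mu$-measure}. \tag{4.3}$$

### 4.2. Estimates on the noise

In both settings $X_j=\Phi_j(X_{j-1})$, where the $\Phi_j$ are i.i.d. copies of a random volume preserving diffeomorphism $\Phi$. Thus $Tb=\mathbb E[b\circ\Phi]$ and $Pa=\mathbb E[a\circ\Phi^{-1}]$.

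**Lemma 4.1.** *There is a random variable $\xi\ge1$, with every moment bounded uniformly in $\epsilon\le1$, such that*
$$\operatorname{dist}_{C^1}(\Phi,f)+\operatorname{dist}_{C^1}(\Phi^{-1},f^{-1})\le\epsilon\xi, \tag{4.4}$$
$$|\nabla Tb|\le\epsilon^{-1}\,\mathbb E\big[\xi\,|b|\circ\Phi\big],\qquad|\nabla Pa|\le\epsilon^{-1}\,\mathbb E\big[\xi\,|a|\circ\Phi^{-1}\big]. \tag{4.5}$$

*Proof.* In setting (I) we take $\xi=C(1+|\zeta|)$, and (4.5) follows by differentiating the Gaussian kernel.

In setting (II), $\Phi$ is the time-one map of the stochastic flow $\phi_t$. This flow is smooth in $(x,\epsilon)$, and all its derivatives have bounded moments [15, Chapter 4]. With Sobolev's inequality, this gives (4.4) for $\Phi$.

For a unit vector $v\in T_xM$, let $h_t$ be the solution of minimal norm of $\sqrt2\sum_i h_t^iV_i(\phi_tx)=D\phi_t(x)v$. The Bismut–Elworthy–Li formula [8] reads
$$d(Tb)(x)v=\epsilon^{-1}\,\mathbb E\Big[b(\Phi x)\sum_i\int_0^1h^i_t\,dB_t^i\Big].$$
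The stochastic integral and its derivatives in $(x,v)$ have bounded moments. By Sobolev's inequality, so does its supremum over $(x,v)$. This gives the first bound in (4.5).

Finally, $\Phi^{-1}$ is the time-one map of the same equation with drift $-V_0$, driven by the reversed Brownian motion. The remaining bounds follow in the same way. ∎

For each $\kappa>0$ we have $\mathbb E[\xi;\,\xi>\epsilon^{-\kappa}]\le\epsilon^2$ when $\epsilon$ is small. A diagonal argument gives $\ell=\ell(\epsilon)$ such that
$$\ell\to\infty,\qquad\ell=o(L),\qquad\mathbb E[\xi;\,\xi>e^\ell]\le\epsilon^2.$$
All times considered below are at most $4L/\lambda_*$. Let $\mathcal G$ be the event that $\xi_j\le e^\ell$ at all these times. Then
$$\mathbb E[\xi_1;\,\mathcal G^c]\le CL\epsilon^2. \tag{4.6}$$

**Remark 4.2.** Everything above is preserved when $(f,\Phi,e_u,e_s,u)$ is replaced by $(f^{-1},\Phi^{-1},e_s,e_u,u\circ f^{-1})$. This *time reversal* exchanges $P$ with $T$ and $\tau^+$ with $\tau^-$. It leaves $\lambda$ and $\lambda_*$ unchanged.

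### 4.3. Comparison with the zero-noise dynamics

**Lemma 4.3.** *On $\mathcal G$, the following hold for every initial point and all $0\le j\le n$.*

1. *We have*
$$\operatorname{dist}(X_j,f^jX_0)\le C\epsilon e^{\ell+S_j^+(X_0)},\qquad \operatorname{dist}(X_{n-j},f^{-j}X_n)\le C\epsilon e^{\ell+S_j^-(X_n)}.$$
2. *If $j\le\tau^+(X_0)$, then $\big|\sum_{i<j}u(X_i)-S_j^+(X_0)\big|\le C\ell$. If $j\le\tau^-(X_n)$, then $\big|\sum_{n-j\le i<n}u(X_i)-S_j^-(X_n)\big|\le C\ell$.*
3. *Uniformly in $j$ and $n$, $\ \sum_{j\le i<n}u(X_i)\ge\lambda_*(n-j)-o(L)$.*

*Proof.* By time reversal it suffices to prove the forward statements. Put $D_i=\operatorname{dist}(X_i,f^iX_0)$ and $S_i=S_i^+(X_0)$. Since $\|Df\|=e^u$ and $u$ is Lipschitz,
$$D_{i+1}\le e^{u(f^iX_0)}D_i+CD_i^2+C\epsilon e^\ell.$$
Therefore $Z_i=e^{-S_i}D_i$ satisfies
$$Z_{i+1}\le(1+CD_i)Z_i+C\epsilon e^{\ell-u_0(i+1)}.$$
Let $C_1=C\sum_{i\ge1}e^{-u_0i}$, and suppose that $\epsilon e^{\ell+S_j}\le c$ for a small constant $c$. We show by induction that $Z_i\le2C_1\epsilon e^\ell$ for $i\le j$. Indeed, if this holds at all earlier times, then $u\ge u_0$ gives $C\sum_{k<i}D_k\le C'\epsilon e^{\ell+S_j}\le\log2$. So the product of the factors $1+CD_k$ is at most $2$, and the bound follows at time $i$. If instead $\epsilon e^{\ell+S_j}>c$, then (1) is trivial because $M$ is bounded.

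For (2), the indices $i$ with $S_i\le L-\ell$ contribute at most $C$, by (1). At most $C\ell$ other indices lie below $\tau^+(X_0)$.

For (3), fix $\eta>0$ and use (4.2) to choose $k$ with $S_k^+\ge(\lambda_*-\eta)k$ on $M$. On each block of $k$ steps, the path is within $o(1)$ of a true orbit. Sum over the blocks and let $\eta\to0$. ∎

By (2) and $u\ge u_0$, there is an integer $\ell_1$ with $\ell\le\ell_1\le C\ell$ such that, on $\mathcal G$,
$$\sum_{i=1}^{n-1}u(X_i)\ge L+\ell\qquad\text{whenever }n\ge\tau^+(X_0)+\ell_1, \tag{4.7}$$
and such that the time-reversed statement also holds.

## 5. Smoothing along the Invariant Directions

The first noisy step bounds all first derivatives by $C/\epsilon$. The linearized flow then removes the factor $1/\epsilon$ in one direction.

**Lemma 5.1.** *Let $q\in[1,\infty]$ and $n\ge t+\ell_1$. If $a$ vanishes outside $\{\tau^+\le t\}$ and $b$ vanishes outside $\{\tau^-\le t\}$, then*
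$$\|D_uP^na\|_q\le C\|a\|_q,\qquad\|D_sT^nb\|_q\le C\|b\|_q .$$

*Proof.* By time reversal, we only prove the first bound. Put $a_j=P^ja$. These functions are smooth for $j\ge1$, and (4.5) gives $\|\nabla a_j\|_q\le C\epsilon^{-1}\|a\|_q$.

By (4.1), (4.4) and the Lipschitz continuity of $e_u$ and $u$,
$$D\Phi^{-1}(z)\,e_u(z)=\pm e^{-u(w)}e_u(w)+O(\epsilon\xi),\qquad w=\Phi^{-1}z.$$
With $Qh=P(e^{-u}h)$, it follows that
$$|D_ua_{j+1}|\le Q|D_ua_j|+C\epsilon\,\mathbb E\big[\xi\,|\nabla a_j|\circ\Phi^{-1}\big].$$
The last term has $L^q$ norm at most $C\|a\|_q$, and $\|Q\|_{L^q\to L^q}\le e^{-u_0}$. Iterating,
$$\|D_ua_n\|_q\le\big\|Q^{n-1}|D_ua_1|\big\|_q+C\|a\|_q .$$

We now apply (4.5) to $D_ua_1$. Writing $X_i(x)$ for the path started at $x$, we get
$$Q^{n-1}|D_ua_1|\le C\epsilon^{-1}\,\mathbb E\Big[\xi_1\Big(|a|\,e^{-\sum_{i=1}^{n-1}u(X_i(\cdot))}\Big)\circ(\Phi_n\circ\dots\circ\Phi_1)^{-1}\Big].$$
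On $\mathcal G$, (4.7) gives $\xi_1e^{-\sum u(X_i(x))}\le\epsilon$ wherever $a(x)\neq0$. The contribution of $\mathcal G^c$ is controlled by (4.6). Minkowski's inequality and preservation of volume bound the $L^q$ norm of the right-hand side by $C\|a\|_q$. ∎

## 6. Decay of Correlations

### 6.1. Averaging operators

Let $g^t$ and $h^t$ be the flows of the $C^1$ fields $e_u$ and $e_s$. For small $r>0$, define
$$A_r\psi=\frac1{2r}\int_{-r}^r\psi\circ g^t\,dt,\qquad B_r\psi=\frac1{2r}\int_{-r}^r\psi\circ h^t\,dt.$$
In setting (II), let $C_r$ be the analogous average along $V_0$. In setting (I), let $C_r$ be the identity.

Let $q,q'$ be conjugate exponents. Integration by parts along $e_u$, and integration along $e_s$, give
$$|\langle a,\psi-A_r\psi\rangle|\le Cr\big(\|a\|_q+\|D_ua\|_q\big)\|\psi\|_{q'},\qquad\|b-B_rb\|_{q'}\le Cr\|D_sb\|_{q'}. \tag{6.1}$$

**Lemma 6.1.** *Let $r$ be small.*

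1. *The operator $A_rB_rC_r$ has a bounded kernel $k_r(w,w')$, and $w\mapsto k_r(w,\cdot)$ is continuous into $L^1$. In particular, it is compact from $L^\infty$ to $C(M)$.*
2. *The operator $A_rB_r$ is compact on $L^2$.*

*Proof.* Start at $w$ and follow each field of the frame in turn, for times in $[-r,r]$. The map from these times to the end point is a $C^1$ embedding with Jacobian close to one, and it depends continuously on $w$. This proves (1), and also (2) in setting (I).

In setting (II), it suffices to show that $A_rB_r(A_rB_r)^*$ is compact. This operator has the form
$$\psi\longmapsto\int_{|t_1|,|t_2|\le r,\ |s|\le2r}\psi\big(g^{t_2}h^sg^{t_1}w\big)\,J(w,t_1,s,t_2)\,dt_1\,ds\,dt_2,$$
with $J$ bounded. The part of the integral with $|s|\le\eta$ has operator norm at most $C(r)\eta$.

For the rest, consider the map $(t_1,s,t_2)\mapsto g^{t_2}h^sg^{t_1}w$, and put $w_1=g^{t_1}w$. Up to a factor close to one, the absolute value of its Jacobian is the volume spanned at $h^sw_1$ by the three vectors
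$$e_u,\qquad e_s,\qquad Dh^s\,e_u(w_1).$$
The first two span $\ker\alpha$, so this volume equals $|\alpha(Dh^se_u(w_1))|$. Since $\alpha(e_s)=0$, Cartan's formula gives
$$\alpha\big(Dh^se_u(w_1)\big)=s\,d\alpha(e_s,e_u)(w_1)+o(s),$$
uniformly in $w_1$. The contact condition says that $d\alpha(e_s,e_u)$ never vanishes. Hence the Jacobian is at least $c\eta$ in absolute value on $\eta\le|s|\le2r$.

By the inverse function theorem and compactness, this parameter region is covered by boundedly many cubes on which the map is injective, uniformly in $w$. The corresponding part of the operator thus has a bounded kernel, so it is compact. Letting $\eta\to0$ completes the proof. ∎

### 6.2. Weak convergence to equilibrium

**Lemma 6.2.** *For every $\psi\in C(M)$ and $H>0$,*
$$\lim_{k\to\infty}\ \limsup_{\epsilon\to0}\ \sup_{\|a\|_1+\|D_ua\|_1\le H}\big|\langle P^ka,\psi\rangle-\Pi a\,\Pi\psi\big|=0 .$$

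*Proof.* For fixed $k$, $T^k\psi$ converges uniformly to $\psi_k=\psi\circ f^k$ as $\epsilon\to0$. So it suffices to study $\langle a,\psi_k\rangle$.

The map $f^k$ expands neither $e_s$ nor $V_0$. Hence $\|\psi_k-B_rC_r\psi_k\|_\infty\to0$ as $r\to0$, uniformly in $k$. By (6.1),
$$\langle a,\psi_k\rangle-\langle a,A_rB_rC_r\psi_k\rangle\to0\qquad(r\to0),$$
uniformly in $k$ and $a$. For fixed $r$, mixing and Lemma 6.1(1) show that $A_rB_rC_r\psi_k\to\Pi\psi$ uniformly as $k\to\infty$. ∎

**Lemma 6.3.** *Let $t\le n$, and let $X_0$ have a density that vanishes outside $\{\tau^+\le t\}$. Uniformly in these data,*
$$\mathbb E\Big|\sum_{j=t}^{n-1}\big(u(X_j)-\lambda\big)\Big|=o(L).$$

*Proof.* Fix $\eta>0$. Choose $N$ such that $\psi=|S_N^+/N-\lambda|$ has mean less than $\eta$. By Lemma 5.1 with $q=1$ and Lemma 6.2, we have $\mathbb E\psi(X_j)\le2\eta$ for all $j\ge t+2\ell_1$. On $\mathcal G$, the sum of $u$ over $X_j,\dots,X_{j+N-1}$ equals $S_N^+(X_j)+o(1)$. Summing over blocks of length $N$ bounds the expectation by $2\eta n+o(L)$. ∎

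### 6.3. Decorrelation of separated time intervals

**Proposition 6.4.** *Let $t+s+3\ell_1\le n$. Suppose that $a$ vanishes outside $\{\tau^+\le t\}$ and $b$ vanishes outside $\{\tau^-\le s\}$. Uniformly in these data,*
$$|\langle a,(T^n-\Pi)b\rangle|\le o(1)\,\|a\|_2\|b\|_2 .$$
*In setting (I), the same bound holds with $\|a\|_1\|b\|_\infty$ on the right.*

*Proof.* Let $(q,q')$ be $(2,2)$ or $(1,\infty)$, and normalize $\|a\|_q=\|b\|_{q'}=1$. Put $a'=P^{n-s-\ell_1}a$ and $b'=T^{s+\ell_1}b$. By Lemma 5.1 and (6.1),
$$\langle a,T^nb\rangle=\langle a',b'\rangle=\langle a',A_rB_rb'\rangle+O(r),\qquad \Pi(A_rB_rb')=\Pi b+O(r).$$

Fix $r$. By Lemma 6.1, there is a finite family of continuous functions, independent of $\epsilon$, that contains some $\psi$ with $\|A_rB_rb'-\psi\|_{q'}\le r$.

For each fixed $k$, we have $a'=P^ka''$ with $a''=P^{n-s-\ell_1-k}a$. Since $k\le\ell_1$ for small $\epsilon$, Lemma 5.1 bounds $\|a''\|_1+\|D_ua''\|_1$ by a constant independent of $k$. Lemma 6.2 then gives $\langle a',\psi\rangle=\Pi a\,\Pi\psi+o(1)$ for every $\psi$ in the finite family.

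Altogether, $\langle a,T^nb\rangle=\Pi a\,\Pi b+O(r)+o(1)$. Let $r\to0$. ∎

## 7. Estimate of the Operator Norm

### 7.1. Heuristic explanation

The point $X_0$ determines the path up to time $\tau^+(X_0)$, and $X_n$ determines it back to time $n-\tau^-(X_n)$. An observable survives if it can be read from the overlap of these two intervals. It can force the path to expand at the slowest rate $\lambda_*$ on an overlap of length $m\le L/\lambda_*$. Outside the overlap the path remains typical and expands at rate $\lambda$. This suggests the survival time
$$m+\frac{2(L-\lambda_*m)}{\lambda}.$$
The expression is linear in $m$, and its two extreme values are $2L/\lambda$ and $L/\lambda_*$. The next two propositions make this rigorous. Since $d_2$ is non-increasing, together they prove Theorem 2.2.

### 7.2. Upper bound

**Proposition 7.1.** *Let $0<\eta<1/\lambda_*$ and $n=\lceil(c_*+\eta)L\rceil$. Then $d_2(n)\to0$.*

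*Proof.* Let $\kappa>0$ be small in terms of $\eta$, and put $\omega=\lceil\kappa L\rceil$. The constants $C$ in this proof do not depend on $\kappa$. For multiples $t,s$ of $\omega$, define
$$\mathcal A_t=\{t-\omega<\tau^+\le t\},\qquad \mathcal B_s=\{s-\omega<\tau^-\le s\}.$$
By (4.3), these sets are empty unless $t,s\le L/\lambda_*+2\omega\le n$. The number of relevant pairs is therefore bounded as $\epsilon\to0$. It suffices to show that each block $\mathbf 1_{\mathcal A_t}(T^n-\Pi)\mathbf 1_{\mathcal B_s}$ has $L^2$ operator norm $o(1)$. Put $m=t+s-n$, so that $m\le n$.

**[Case 1: $m\le-\omega$]** The claim is Proposition 6.4, because $\omega\ge3\ell_1$.

**[Case 2: $m>-\omega$]** Since $n\ge(2/\lambda+\eta)L$, one of $t-\omega$ and $s-\omega$ exceeds $(1/\lambda+\eta/4)L$. By (4.3), the operator $\mathbf 1_{\mathcal A_t}\Pi\mathbf 1_{\mathcal B_s}$ has norm $\sqrt{\mu(\mathcal A_t)\mu(\mathcal B_s)}\to0$. It remains to bound $\mathbf 1_{\mathcal A_t}T^n\mathbf 1_{\mathcal B_s}$. Define
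$$w_+=\lambda_*m+\lambda(n-t),\qquad w_-=\lambda_*m+\lambda(n-s).$$
Because $-\omega<m\le n$ and $\min\{2\lambda_*,\lambda\}=2/c_*$,
$$w_++w_-=2\lambda_*m+\lambda(n-m)\ge2n/c_*-C\omega .$$
Time reversal exchanges $w_+$ with $w_-$ and replaces the block by its adjoint. We may thus assume that
$$w_+\ge(1+\eta/c_*)L-C\omega. \tag{7.1}$$

Let $X_0$ have any density that vanishes outside $\mathcal A_t$, and set $W=\sum_{j=n-s}^{n-1}u(X_j)$. We apply Lemma 6.3 to the times in $[t,n)$. If $m\ge0$, we apply Lemma 4.3(3) to the $m$ times in $[n-s,t)$. If $m<0$, then $W$ omits at most $\omega$ of the times in $[t,n)$. In both cases,
$$W\ge w_+-C\omega\quad\text{with high probability}. \tag{7.2}$$
On the other hand, if $\mathcal G$ holds and $X_n\in\mathcal B_s$, then $s-\omega<\tau^-(X_n)\le s$. Lemma 4.3(2) then gives $W\le L+C\omega$. For small $\kappa$ this contradicts (7.1) and (7.2).

Therefore $\mathbb P(X_n\in\mathcal B_s)\to0$, uniformly in the initial density. Equivalently, $\mathbf 1_{\mathcal A_t}T^n\mathbf 1_{\mathcal B_s}$ has norm $o(1)$ on $L^\infty$. Its norm on $L^1$ is at most one, so its norm on $L^2$ tends to zero by interpolation. ∎

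### 7.3. Lower bound

**Proposition 7.2.** *Let $\eta\in(0,1)$. If $n=\lfloor2(1-\eta)L/\lambda\rfloor$ or $n=\lfloor(1-\eta)L/\lambda_*\rfloor$, then $d_2(n)\to1$.*

*Proof.* Since $d_2\le1$, only the lower bound needs proof.

**[Case 1: typical orbits]** Let $n=\lfloor2(1-\eta)L/\lambda\rfloor$, and write $n=t+s$ with $t=\lfloor n/2\rfloor$. Let $X_0\sim\mu$, so that $X_t$ and $X_n$ also have law $\mu$. By the ergodic theorem, $S_t^+(X_0)$ and $S_s^-(X_n)$ are at most $(1-\eta/2)L$ with high probability. By Lemma 4.3(1), both $f^tX_0$ and $f^{-s}X_n$ are then within $o(1)$ of $X_t$. For a smooth $\psi$ with mean zero and $\|\psi\|_2=1$,
$$d_2(n)\ge\langle\psi\circ f^t,T^n(\psi\circ f^{-s})\rangle=\mathbb E[\psi(f^tX_0)\psi(f^{-s}X_n)]\to1 .$$

**[Case 2: a slow orbit]** Let $n=\lfloor(1-\eta)L/\lambda_*\rfloor$. By (4.2), there is a point $x$ with $S_n^+(x)\le(1-\eta)L$. Put $\rho=\epsilon^{\eta/8}$ and
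$$\mathcal O_r=\{z:\operatorname{dist}(f^jz,f^jx)\le r\ \text{ for }0\le j\le n\}.$$
The set $\mathcal O_\rho$ contains a ball of radius $\rho e^{-Cn}$, so $\mu(\mathcal O_\rho)\ge e^{-CL}$. Divide $[\rho,2\rho]$ into steps of length $2\rho^2$. There are at least $c/\rho$ of them, so by the pigeonhole principle some $r\in[\rho,2\rho]$ satisfies
$$\mu(\mathcal O_{r+2\rho^2})\le e^{CL\rho}\mu(\mathcal O_r)=(1+o(1))\,\mu(\mathcal O_r). \tag{7.3}$$

Suppose that $X_0\in\mathcal O_r$ and that $\mathcal G$ holds. Since $u$ is Lipschitz, $S_n^+(X_0)\le(1-\eta)L+1$. Lemma 4.3(1) gives $\operatorname{dist}(X_j,f^jX_0)\le\rho^2$ for $j\le n$, and hence
$$\sum_{j<n}u(X_j)\le(1-\eta)L+2.$$
By Lemma 4.3(2), this rules out $\tau^-(X_n)\le n$, and it then gives $S_n^-(X_n)\le(1-\eta)L+C\ell$. The backward part of Lemma 4.3(1) yields $\operatorname{dist}(X_{n-j},f^{-j}X_n)\le\rho^2$ for $j\le n$. We conclude that $X_n\in\mathcal O':=f^n(\mathcal O_{r+2\rho^2})$.

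Consequently,
$$\langle\mathbf 1_{\mathcal O_r},(T^n-\Pi)\mathbf 1_{\mathcal O'}\rangle\ge\big(\mathbb P(\mathcal G)-\mu(\mathcal O')\big)\mu(\mathcal O_r)=(1-o(1))\,\mu(\mathcal O_r).$$
By (7.3), the product of the $L^2$ norms of the two indicators is $(1+o(1))\mu(\mathcal O_r)$. Hence $d_2(n)\to1$. ∎

## 8. Proof of Theorem 2.4

Fix a small $\eta>0$.

**[Step 1]** Upper bound.

Let $n=\lceil(1/\lambda+1/\lambda_*+\eta)L\rceil$ and $\mathcal B=\{\tau^-\le(1/\lambda+\eta/3)L\}$. By (4.3), $\mu(\mathcal B)\to1$, and $\tau^+\le(1/\lambda_*+\eta/3)L$ everywhere. The $L^1$–$L^\infty$ form of Proposition 6.4 gives
$$\int_{\mathcal B}|P^na-1|\,d\mu\to0,$$
uniformly over probability densities $a$. Since $\mu(\mathcal B)\to1$ and $P^na$ has total mass one, it follows that $\|P^na-1\|_1\to0$. From any starting point, $X_1$ has a density. Hence $d_{\rm TV}(n+1)\to0$.

**[Step 2]** Lower bound.

Let $t=\lfloor(1-\eta)L/\lambda_*\rfloor$, $s=\lfloor(1-\eta)L/\lambda\rfloor$ and $n=t+s$. By (4.2), we can start from a point $x$ with $S_t^+(x)\le(1-\eta)L$. Define
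$$G=\big\{y:\ S_s^-(y)\le(1-\eta/2)L,\ \ \operatorname{dist}(f^{-s}y,f^tx)>\epsilon^{\eta/4}\big\}.$$
The ergodic theorem and preservation of area give $\mu(G)\to1$.

Suppose that $\mathcal G$ holds and $X_n\in G$. By Lemma 4.3(1), both $f^tx$ and $f^{-s}X_n$ lie within $Ce^\ell\epsilon^{\eta/2}$ of $X_t$. This contradicts the definition of $G$. Thus $\mathbb P_x(X_n\in G)\le\mathbb P(\mathcal G^c)\to0$, and so $d_{\rm TV}(n)\to1$. Letting $\eta\to0$ completes the proof. ∎

## References

[1] D. V. Anosov. Geodesic flows on closed Riemannian manifolds of negative curvature. *Proc. Steklov Inst. Math.* 90 (1967).

[2] G. Barrera and M. Jara. Thermalisation for small random perturbations of dynamical systems. *Ann. Appl. Probab.* 30 (2020).

[3] J. Bedrossian, A. Blumenthal and S. Punshon-Smith. Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier–Stokes. *Probab. Theory Related Fields* 179 (2021).

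[4] M. Blank, G. Keller and C. Liverani. Ruelle–Perron–Frobenius spectrum for Anosov maps. *Nonlinearity* 15 (2002).

[5] W. Cooperman, G. Iyer and S. Son. A Harris theorem for enhanced dissipation, and an example of Pierrehumbert. arXiv:2403.19858.

[6] M. Coti Zelati, M. G. Delgadino and T. M. Elgindi. On the relation between enhanced dissipation timescales and mixing rates. *Comm. Pure Appl. Math.* 73 (2020).

[7] T. M. Elgindi, K. Liss and J. C. Mattingly. Optimal enhanced dissipation and mixing for a time-periodic, Lipschitz velocity field on $\mathbb T^2$. arXiv preprint (2023).

[8] K. D. Elworthy and X.-M. Li. Formulae for the derivatives of heat semigroups. *J. Funct. Anal.* 125 (1994).

[9] A. Fannjiang, S. Nonnenmacher and L. Wołowski. Dissipation time and decay of correlations. *Nonlinearity* 17 (2004).

[10] A. Fannjiang and L. Wołowski. Noise induced dissipation in Lebesgue-measure preserving maps on $d$-dimensional torus. *J. Stat. Phys.* 113 (2003).

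[11] Y. Feng and G. Iyer. Dissipation enhancement by mixing. *Nonlinearity* 32 (2019).

[12] S. Hurder and A. Katok. Differentiability, rigidity and Godbillon–Vey classes for Anosov flows. *Publ. Math. IHÉS* 72 (1990).

[13] G. Iyer, E. Lu and J. Nolen. Using Bernoulli maps to accelerate mixing of a random walk on the torus. arXiv:2303.03528.

[14] A. Katok and B. Hasselblatt. *Introduction to the Modern Theory of Dynamical Systems.* Cambridge University Press, 1995.

[15] H. Kunita. *Stochastic Flows and Stochastic Differential Equations.* Cambridge University Press, 1990.

[16] S. Lee, M. Ramil and I. Seo. Asymptotic stability and cut-off phenomenon for the underdamped Langevin dynamics. arXiv:2311.18263.

[17] J. Lewowicz. Lyapunov functions and topological stability. *J. Differential Equations* 38 (1980).

[18] T.-C. Liang and M. West. Numerical evidence for cutoffs in chaotic microfluidic mixing. *Proc. ASME Dynamic Systems and Control Conference* (2008).

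[19] L. Melzi. Optimal mixing and enhanced dissipation for a smooth velocity field in any spatial dimension. arXiv:2609.32535.

[20] Z. Tao and M. Zworski. Optimal enhanced dissipation for contact Anosov flows. arXiv preprint (2023).

[21] M. Wojtkowski. Invariant families of cones and Lyapunov exponents. *Ergodic Theory Dynam. Systems* 5 (1985).
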